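\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\tent}{t_{\rm ent}}
\newcommand{\trw}{t_{\rm RW}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\drw}{d_{\rm RW}}
\newcommand{\Hrw}{H_{\rm RW}}
\DeclareMathOperator{\var}{Var}

\begin{document}
\title[Block Averages on arbitrary hypergraphs]{Block Averages on arbitrary hypergraphs:\\ entropic time and cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study repeated averaging over the blocks of an arbitrary weighted hypergraph on $n$ sites, with blocks of size $n^{o(1)}$. We prove that total variation cutoff occurs, at an entropic time, whenever the entropy produced during one mixing time of the associated random walk is $o(\log n)$. No symmetry, curvature or local structure is assumed. On every vertex-transitive weighted graph, the mixing window is at most of the order of the geometric mean of the mixing times of the process and of the walk, and this is sharp. Whenever the process is much slower than the walk, we give a necessary and sufficient condition for cutoff, and describe the mixing profiles through first passage times of subordinators. Finally, on transitive hypergraphs whose walk has a weak equipartition property, the mixing time is asymptotic to the larger of the entropic time and the mixing time of the walk. In particular, on Abelian Cayley graphs of degree $n^{o(1)}$, cutoff for the walk implies cutoff for the averaging process.
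\end{abstract}
\maketitle

\section{Introduction}

Place a unit of mass on one of $n$ sites, and let some subsets of the sites, called blocks, ring at prescribed rates. Each time a block rings, the mass it contains is spread evenly over it. The expected mass profile is the law of a random walk, so the process cannot equilibrate before this walk does. It may take much longer, because the mass has to be broken into pieces of size about $1/n$. For uniformly chosen pairs, the walk mixes in order $n$ steps, while Chatterjee, Diaconis, Sly and Zhang \cite{CDSZ} showed that the mass equilibrates abruptly after $\frac12n\log_2 n$ steps. Caputo, Quattropani and Sau \cite{CQS24} treated uniformly chosen blocks of random size. They identified the cutoff time as an \emph{entropic time}, and showed that for blocks of a fixed size cutoff is equivalent to an \emph{entropic product condition}.

Both proofs rely on the mean field geometry, in which fragments of mass hardly ever meet before equilibrium. This leaves open whether cutoff at the entropic time belongs to that geometry or to averaging itself. In this paper we show that it is a general phenomenon.

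Let $\trw$ be the mixing time of the walk. Let $\mu$ be the entropy that the process produces in time $\trw$ from the most favorable site, plus the logarithm of the largest block size. On \emph{every} weighted hypergraph for which $\mu/\log n$ is small, we prove that
\[
\tmix(\eps)=\tent\Big(1+O_\eps\big(\sqrt{\mu/\log n}\,\big)\Big)
\]
(Theorem \ref{th:cutoff}). For example, the averaging process has cutoff on any sequence of weighted graphs whose walk mixes in $o(\log n)$ jumps. On every vertex-transitive weighted graph we obtain
\[
\tmix(\eps)-\tmix(1-\eps)\le C_\eps\sqrt{\trw\,\tmix}
\]
(Theorem \ref{th:transitive}). Thus, on such graphs, cutoff can fail only if the process is as fast as its walk, up to a constant factor.

Without symmetry, the condition $\tmix\gg\trw$ does not force cutoff. In this regime we show that cutoff is equivalent to linear growth of the mean entropy, and that the general limiting behavior is governed by a subordinator (Theorem \ref{th:profiles}). To cover the remaining regime $\tmix\asymp\trw$, we prove that the mixing time is asymptotically $\max\{\tent,\trw\}$ on transitive hypergraphs, under a hypothesis on the walk alone (Theorem \ref{th:max}).

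The proofs follow an infinitesimal chunk of mass, as in \cite{CQS24}. In place of the size of its fragment, which is of little use when fragments merge, we track the total mass at its site. Minus the logarithm of this mass is subadditive in time. The key fact is that it is nearly \emph{additive} over two time intervals separated by a few multiples of $\trw$, whatever the geometry. This follows from a decoupling inequality whose constant depends only on the block size (Lemma \ref{lem:dec}).

We now discuss earlier work. The $L^2$ theory of the process is due to Aldous and Lanoue \cite{AL} on graphs and to Spiro \cite{Spiro} on hypergraphs. A general entropic lower bound is proved in \cite{MSW}, and finite-dimensional geometries are treated in \cite{QS}. Beyond mean field, total variation cutoff was, to our knowledge, available only for specific families: the hypercube and complete bipartite graphs \cite{CQS23}, and random regular graphs, by recent work of Yao and Zhang \cite{YZ} (see \cite{CQS26} for the $L^2$ distance). The mass seen by a typical chunk also determines the cutoff time in \cite{YZ}. We do not recover the results of \cite{YZ}, nor the Gaussian profiles of \cite{CDSZ,CQS24}.

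Several of our tools have precedents. Matching a forward and a backward weight across a randomizing step is the strategy of \cite{BS,BCS} for walks on random graphs. Subadditivity of information and concavity of entropy are classical for walks on groups \cite{KV}. The fluctuations of the averaging process around its mean are studied in \cite{Sau}. The equipartition hypothesis is a weak form of the entropic concentration of Salez \cite{Salez}, and we verify it by the method of Pedrotti and Salez \cite{P-S}.

\section{Model and main results}

\subsection{Block Averages on a weighted hypergraph}
Let $V$ be a set of $n\ge2$ sites and let $\pi$ be the uniform distribution on $V$. A \emph{weighted hypergraph} is a family of rates $\alpha_A\ge0$, indexed by the sets $A\subset V$ with $|A|\ge2$. We assume that the blocks of positive rate connect $V$, and we write $k$ for their maximal size. The case $k=2$ is that of a weighted graph. The hypergraph is \emph{transitive} if the permutations preserving the rates act transitively on $V$.

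Let $\Psi_A$ be the matrix that averages a vector over $A$ and leaves its other coordinates unchanged. It is a doubly stochastic orthogonal projection. Each block $A$ rings according to an independent Poisson clock of rate $\alpha_A$, and $\omega$ denotes the collection of clocks. Let $M_{s,t}$ be the product, in chronological order, of the matrices $\Psi_A$ over the rings in $(s,t]$. The process started at $x$ is the row vector $\eta^x_t=M_{0,t}(x,\cdot)$. Its mean is given by the symmetric random walk
\[
P_t=\E M_{0,t}=e^{t\mathcal L},\qquad \mathcal L=\sum_A\alpha_A(\Psi_A-\Id).
\]
The model of \cite{CQS24} with block size $X$, run in continuous time, corresponds to $\alpha_A=\Prob(X=|A|)/\binom n{|A|}$. Define
\[
d(t)=\max_x\E\|\eta_t^x-\pi\|_{\rm TV},\qquad
\drw(t)=\max_x\|P_t(x,\cdot)-\pi\|_{\rm TV}.
\]
Both functions are continuous and non-increasing, and $\drw\le d$ by Jensen's inequality. Let $\tmix(\eps)$ and $\trw(\eps)$ be the first times at which they are at most $\eps$. We omit $\eps$ when it equals $1/4$.

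Asymptotic statements refer to sequences of hypergraphs with $n\to\infty$. We write $a\ll b$ if $a/b\to0$, $a\sim b$ if $a/b\to1$, and $a\asymp b$ if $a/b$ and $b/a$ are bounded. \emph{Cutoff} means that $\tmix(\eps)\sim\tmix$ for every $\eps\in(0,1)$.

\subsection{Entropic time and other timescales}
The \emph{chunk} $(U_t)_{t\ge0}$ is a particle that moves to a uniformly chosen site of $A$ whenever a block $A$ containing it rings. Given $\omega$, it is a Markov chain with transition matrices $M_{s,t}$. We write $\Prob_x$ for the joint law of $(\omega,U)$ when $U_0=x$, and $\Prob$ for the stationary law, under which $U_0$ is uniform. The \emph{information} gathered during $(s,t]$ is
\[
I(s,t)=-\log M_{s,t}(U_s,U_t).
\]
Then $H_x(t)=\E_xI(0,t)$ is the expected Shannon entropy of $\eta_t^x$, and $H(t)=\E I(0,t)$ is its average over $x$. We define the \emph{entropic time} by linear extrapolation from half of the equilibrium entropy:
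\begin{equation}
\tent=2\inf\big\{t:\ H(t)\ge\tfrac12\log n\big\}.
\end{equation}
We also set
\begin{equation}
\mu(t)=\log k+\max_xH_x(t),\qquad \mu=\mu(\trw).
\end{equation}
Finally, $\trel$ denotes the inverse spectral gap of $\mathcal L$. We recall the standard bounds (see \cite{LP})
\begin{equation}\label{eq:standard}
\drw(j\,\trw)\le2^{-j}\quad(j\in\N),\qquad \trel\le\trw/\log2 .
\end{equation}

\subsection{Cutoff phenomenon}

\begin{theorem}[Cutoff and cutoff window]\label{th:cutoff}
For each $\eps\in(0,1)$ there are constants $c_\eps,C_\eps>0$ such that every weighted hypergraph with $\mu\le c_\eps\log n$ satisfies
\[
|\tmix(\eps)-\tent|\le C_\eps\,\tent\sqrt{\frac{\mu}{\log n}} .
\]
In particular, the condition $\mu\ll\log n$ implies cutoff at $\tent$.
\end{theorem}

For uniformly chosen blocks of size $k$ one has $\mu\asymp\log k$. The condition is then the entropic product condition of \cite{CQS24}, which is necessary in that model, and the bound has the order of the window found there.

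The hypothesis can be checked without solving the model. On a graph, the information increases by at most $\log 2$ at each ring that involves the chunk, and the chunk jumps at such a ring with probability $1/2$. Hence $\mu\le(1+2\mathcal J)\log2$, where $\mathcal J$ is the maximum over starting sites of the expected number of jumps of the walk by time $\trw$.

\begin{corollary}
The averaging process has cutoff on every sequence of weighted graphs with $\mathcal J\ll\log n$.
\end{corollary}

In general $\tent$ depends on how fragments merge. When they rarely do, it takes the mean field value.

\begin{proposition}\label{pr:value}
Suppose that $r=\sum_{A\ni x}\alpha_A$ and $v=\sum_{A\ni x}\alpha_A\log|A|$ do not depend on $x$. Let $\varrho=r^{-1}\max_{x\ne y}\sum_{A\ni x,y}\alpha_A$. If $\mu\ll\log(1/\varrho)$, then there is cutoff at $\tent\sim v^{-1}\log n$.
\end{proposition}

Here $\mu\le\log k+v\,\trw$. For the model of \cite{CQS24} with $X\le n^{o(1)}$, the proposition gives the time $n\log n/\E[X\log X]$. It also gives cutoff after $\frac12n\log_2n$ steps on every $D$-regular graph whose walk mixes in $o(\log D)$ jumps.

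On transitive graphs, the window can be bounded with no reference to entropy and with no further hypothesis.

\begin{theorem}[Transitive graphs]\label{th:transitive}
For each $\eps\in(0,\frac12)$ there is a constant $C_\eps$ such that every transitive weighted graph satisfies
\[
\tmix(\eps)-\tmix(1-\eps)\le C_\eps\sqrt{\trw\,\tmix}.
\]
\end{theorem}

This order is attained on the complete graph \cite{CDSZ}. The bound has the form of that of \cite{DLP} for birth and death chains, with $\trw$ in place of $\trel$. Section \ref{sec:sharp} shows that $\trel$ cannot be used here, and that transitivity cannot be dropped.

\subsection{A cutoff criterion, and mixing profiles}
A subordinator is a non-decreasing L\'evy process started at $0$. We count the zero process as a compound Poisson process.

\begin{theorem}[Criterion and profiles]\label{th:profiles}
Consider any sequence of weighted hypergraphs with $\log k\ll\log n$ and $\tmix\gg\trw$.
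\begin{enumerate}
\item[(a)] Cutoff occurs if and only if $H(\tent)\sim\log n$, and in that case $\tmix\sim\tent$. Cutoff always occurs if the hypergraphs are transitive.
\item[(b)] Every subsequence has a further subsequence along which, for some subordinator $S$ and all $\beta>0$,
\[
I(0,\beta\tmix)/\log n\longrightarrow 1\wedge S_\beta\quad\text{in law under }\Prob .
\]
Unless $S$ is compound Poisson, $d(\beta\tmix)\to\Prob(S_\beta<1)$ at every continuity point $\beta>0$ of the limit.
\end{enumerate}
\end{theorem}

\subsection{Comparable timescales}
On a transitive hypergraph, let $\Hrw(t)$ be the entropy of $P_t(x,\cdot)$. We say that the walk has the \emph{equipartition property} if
\begin{equation}\label{eq:AEP}
\sup_{t\ge0}\ \E\,\big|\log P_t(U_0,U_t)+\Hrw(t)\big|\ll\log n .
\end{equation}

\begin{theorem}[The two obstructions]\label{th:max}
Consider transitive hypergraphs with $\log k\ll\log n$ that satisfy \eqref{eq:AEP}. For all $0<\eps'<\eps<1$,
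\[
(1-o(1))\max\{\tent,\trw(\eps)\}\le\tmix(\eps)\le(1+o(1))\max\{\tent,\trw(\eps')\}.
\]
In particular, if the walk has cutoff, then the Block Average process has cutoff at $\max\{\tent,\trw\}$.
\end{theorem}

\begin{corollary}\label{cor:abelian}
The conclusions of Theorem \ref{th:max} hold for the averaging process, with equal edge rates, on all Cayley graphs of degree $n^{o(1)}$ whose generating set is invariant under conjugation. In particular, they hold on all Abelian Cayley graphs of degree $n^{o(1)}$.
\end{corollary}

Every cutoff theorem for these walks, such as those in \cite{Salez,P-S,BHS}, therefore passes to the averaging process. Either term in the maximum may dominate. On the hypercube it is $\trw$ \cite{CQS23}. On the Cayley graph of $S_m$ generated by transpositions, with each site ringing at rate one, the walk has cutoff at $m\log m$ \cite{DS}, whereas $\tent\ge\log_2m!$ is larger by a constant factor.

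\subsection{Outline of the paper}
Section \ref{sec:tools} develops the properties of the information and proves the decoupling inequality. Section \ref{sec:cutoff} proves Theorem \ref{th:cutoff}, Proposition \ref{pr:value} and Theorem \ref{th:transitive}. Theorem \ref{th:profiles} is proved in Section \ref{sec:profiles}, and Theorem \ref{th:max} and its corollary in Section \ref{sec:max}. Section \ref{sec:sharp} gives two counterexamples. Below, $\tau=\trw$, the norms $\|\cdot\|_q$ refer to counting measure on $V$, and $c,C$ are positive absolute constants that may change from line to line.

\section{Chunks \& information}\label{sec:tools}

\subsection{Basic properties}
Since $M_{r,t}=M_{r,s}M_{s,t}$ and all entries lie in $[0,1]$,
\begin{equation}\label{eq:sub}
0\le I(r,t)\le I(r,s)+I(s,t),\qquad r\le s\le t .
\end{equation}
The function $t\mapsto I(0,t)$ changes only when a block $A$ containing the chunk rings, and then it increases by at most $\log|A|$. Under $\Prob_x$, the law of $U_t$ given $\omega$ is $\eta_t^x$. Hence
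\begin{equation}\label{eq:top}
\Prob_x\big(I(0,t)>\log n+a\big)\le e^{-a},\qquad
\E\|\eta^x_t-\pi\|_{\rm TV}=\E_x\big(1-e^{I(0,t)}/n\big)_+ .
\end{equation}
For any vector $\xi$, put $\xi_t=\xi M_{0,t}$. Since $\Psi_A$ is an orthogonal projection,
\begin{equation}\label{eq:energy}
\frac{\rm d}{{\rm d}t}\E\|\xi_t\|_2^2=-\sum_A\alpha_A\E\|\xi_t(\Id-\Psi_A)\|_2^2 .
\end{equation}
The sum is the expected Dirichlet form of the walk at $\xi_t$. As in \cite{AL,Spiro}, this gives
\begin{equation}\label{eq:L2}
d(t)\le\sqrt n\,e^{-t/(2\trel)} .
\end{equation}

\begin{lemma}\label{lem:basic}
Let $x\in V$, $0\le r\le s\le t$, $a>0$ and $j\in\N$.
\begin{enumerate}
\item[(a)] $\Prob\big(I(r,s)>I(0,t)+a\big)\le e^{-a}$.
\item[(b)] $\Prob_x\big(\sup_{u\le t}I(0,u)>7j\,\mu(t)\big)\le2^{-j}$. In particular, $\E_xI(0,s)^4\le C\mu(t)^4$.
\item[(c)] Each $H_x$ is non-decreasing. The function $H$ is continuous and concave, with $H(0)=0$ and $H(\infty)=\log n$.
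\end{enumerate}
\end{lemma}

\begin{proof}
(a) The matrices are doubly stochastic, so
\[
\E\big[e^{I(r,s)-I(0,t)}\mid\omega\big]\le\frac1n\sum_{x,z,z',y}M_{0,r}(x,z)\,M_{s,t}(z',y)\,M_{0,t}(x,y)=1 .
\]
Apply Markov's inequality.

(b) Write $\eta=\eta^x$ and condition on $\omega$. Given $U_s=y$ and the later trajectory, $U_r$ equals $z$ with probability $\eta_r(z)M_{r,s}(z,y)/\eta_s(y)$. The conditional mean of $1/\eta_r(U_r)$ is therefore at most $1/\eta_s(y)$. So $e^{I(0,u)-I(0,t)}$, with $u$ running backward from $t$, is a non-negative supermartingale started at $1$. By the maximal inequality and $2\mu(t)\ge\log4$,
\[
\Prob_x\Big(\sup_{u\le t}I(0,u)>6\mu(t)\Big)\le\Prob_x\big(I(0,t)>4\mu(t)\big)+e^{-2\mu(t)}\le\frac12 .
\]
When $I(0,\cdot)$ first exceeds $6\mu(t)$, it is at most $6\mu(t)+\log k\le7\mu(t)$. Restart at that time, using \eqref{eq:sub} and the strong Markov property, and induct on $j$.

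(c) Averaging does not decrease entropy. Continuity holds because the total rate is finite, and the limit at infinity follows from \eqref{eq:L2}. Let $\mathsf I$ denote mutual information under $\Prob$, so that $\mathsf I(U_0;U_t\mid\omega)=\log n-H(t)$. By stationarity and the Markov property given $\omega$,
\[
H(t+u)-H(t)=\mathsf I(U_u;U_{u+t}\mid U_0,\omega).
\]
This is non-increasing in $t$ by the data processing inequality.
\end{proof}

On a transitive hypergraph, the law of $I(0,t)$ under $\Prob_x$ does not depend on $x$. The informations gathered over disjoint intervals are then independent.

\begin{lemma}\label{lem:boost}
On a transitive hypergraph, if $H(t)\ge\log k$, then for all $r\in\N$ and $a>0$,
\[
\Prob\big(I(0,rt)<\tfrac12H(t)-a\big)\le(1-c)^r+re^{-a}.
\]
\end{lemma}

\begin{proof}
Here $\mu(t)\le2H(t)$. Lemma \ref{lem:basic}(b) and the Paley--Zygmund inequality give $\Prob(I(0,t)\ge H(t)/2)\ge c$. Apply this and Lemma \ref{lem:basic}(a) to $r$ consecutive intervals of length $t$.
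\end{proof}

\subsection{A decoupling inequality}
The next lemma bounds the error made by replacing a stretch of the dynamics with its mean. The bound is the \emph{product} of a term for the past and a term for the future. It involves neither the rates nor the length of the stretch.

\begin{lemma}[Decoupling]\label{lem:dec}
Let $\xi$ be a random row vector and $N$ a random matrix, both with entries in $[0,1]$. Let $M$ have the law of $M_{0,g}$, and suppose that $\xi,M,N$ are independent. For $q\in[1,2]$,
\[
\E\|\xi(M-P_g)N\|_q^q\le2k^{q-1}\;\E\|\xi\|_q^q\;\max_{z}\E\|N(z,\cdot)\|_q^q .
\]
\end{lemma}

\begin{proof}
We first treat $q=1$ and $q=2$, allowing bounded complex entries. For $q=1$ the bound holds with constant $2$, because $M$ and $P_g$ are stochastic.

Let $q=2$. Put $\xi_u=\xi M_{0,u}$, $N_u=P_{g-u}N$ and $b=\max_z\E\|N(z,\cdot)\|_2^2$. Given $\xi$ and $N$, the process $\xi_uN_u$, $u\in[0,g]$, is the Doob martingale of $\xi M_{0,g}N$. When $A$ rings at time $u$, it jumps by $-\xi_{u-}(\Id-\Psi_A)N_u$. Therefore
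\[
\E\|\xi(M-P_g)N\|_2^2=\int_0^g\sum_A\alpha_A\,\E\|\xi_u(\Id-\Psi_A)N_u\|_2^2\,{\rm d}u .
\]
The vector $w=\xi_u(\Id-\Psi_A)$ is supported in $A$ and is independent of $N$. By the Cauchy--Schwarz and Jensen inequalities,
\[
\E\|wN_u\|_2^2\le\E\|w\|_2^2\sum_{z\in A}\E\|N_u(z,\cdot)\|_2^2\le kb\,\E\|w\|_2^2 .
\]
By \eqref{eq:energy}, the integral is at most $kb\,\E\|\xi\|_2^2$.

For $1<q<2$ we interpolate. Let $Z=\E\|\xi\|_q^q\max_z\E\|N(z,\cdot)\|_q^q$. For $0\le\operatorname{Re}\zeta\le1$ set
\[
F(\zeta)=\xi^{q(1-\zeta/2)}\,(M-P_g)\,N^{q(1-\zeta/2)},
\]
where powers are taken entrywise and zero entries remain zero. This is a bounded analytic family of functions on the product of the probability space with $V$. By the two cases above, its $L^1$ norm is at most $2Z$ on $\operatorname{Re}\zeta=0$, and its $L^2$ norm is at most $(kZ)^{1/2}$ on $\operatorname{Re}\zeta=1$. At $\theta=2-2/q$ we have $F(\theta)=\xi(M-P_g)N$. The three lines theorem bounds its $L^q$ norm by $(2Z)^{1-\theta}(kZ)^{\theta/2}$, whose $q$-th power is $2^{2-q}k^{q-1}Z$.
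\end{proof}

\subsection{Additivity, and a general upper bound}
For $R\ge0$ and $a>0$ write
\[
\mathcal E(R,a)=12\,(R+1)^2\sqrt k\,e^{-a/2}.
\]

\begin{lemma}[Additivity across a gap]\label{lem:add}
Let $s,g,t\ge0$ and $u=s+g+t$. Put $I_1=I(0,s)$ and $I_2=I(s+g,u)$. For $x\in V$, $0\le R\le\log n$ and $a>0$,
\begin{equation}\label{eq:add}
\Prob_x\big(I(0,u)<(I_1+I_2)\wedge R-a\big)\le\drw(g)+\mathcal E(R,a).
\end{equation}
Moreover, with $R=\log n$,
\begin{equation}\label{eq:ub}
\E\|\eta_u^x-\pi\|_{\rm TV}\le\Prob_x\big(I_1\wedge R+I_2\wedge R<R+a\big)+\drw(g)+\mathcal E(R,a).
\end{equation}
\end{lemma}

\begin{proof}
Write $\eta=\eta^x_u=\xi MN$, with $\xi=\eta_s^x$, $M=M_{s,s+g}$ and $N=M_{s+g,u}$. Since $N$ is doubly stochastic, $\|\xi P_gN-\pi\|_{\rm TV}\le\drw(g)$.

Define the \emph{level} of $p\in(0,1]$ as $\lfloor R\wedge\log(1/p)\rfloor$. Let $\xi^i$ retain the entries of $\xi$ of level $i$, and let $N^j$ retain the entries of $N$ of level $j$. Then $\|\xi^i\|_2^2\le e^{-i}$ and $\|N^j(z,\cdot)\|_2^2\le e^{-j}$. By Lemma \ref{lem:dec}, the vectors $\Delta_{ij}=\xi^i(M-P_g)N^j$ satisfy
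\begin{equation}\label{eq:Delta}
\E\|\Delta_{ij}\|_2\le\sqrt{2k}\,e^{-(i+j)/2}.
\end{equation}
There are at most $(R+1)^2$ pairs $(i,j)$. Given $\omega$, the vector $\xi^iMN^j$ is the law of $U_u$ restricted to the event $\{\lfloor I_1\wedge R\rfloor=i,\ \lfloor I_2\wedge R\rfloor=j\}$.

On this event, the inequality inside \eqref{eq:add} forces $U_u$ to lie in
\[
B_{ij}=\big\{y:\ \eta(y)>e^{a-2}\max\{e^{-i-j},1/n\}\big\}.
\]
We have $|B_{ij}|\le e^{2-a+i+j}$. Also $B_{ij}\subset B=\{y:\eta(y)>e^{a-2}/n\}$, and $\pi(B)\le e^{2-a}$. The probability in \eqref{eq:add} is thus at most
\begin{align*}
\sum_{i,j}\E\big[(\xi^iMN^j)(B_{ij})\big]
&\le\E\big[(\xi P_gN)(B)\big]+\sum_{i,j}e^{(2-a+i+j)/2}\,\E\|\Delta_{ij}\|_2\\
&\le\drw(g)+e^{2-a}+(R+1)^2\sqrt{2k}\,e^{1-a/2}.
\end{align*}
This proves \eqref{eq:add}.

For \eqref{eq:ub}, let $\nu$ and $\bar\nu$ be the sums of $\xi^iMN^j$ and of $\xi^iP_gN^j$ over the pairs with $i+j\ge\log n+a-2$. Then $\nu\le\eta$ and $\bar\nu\le\xi P_gN$, so
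\[
\|\eta-\pi\|_{\rm TV}=\|(\pi-\eta)_+\|_1\le\|(\pi-\nu)_+\|_1\le\drw(g)+(1-\|\bar\nu\|_1)+\|\nu-\bar\nu\|_1 .
\]
The quantity $1-\E\|\bar\nu\|_1=1-\E\|\nu\|_1$ is at most the probability in \eqref{eq:ub}. The mean of the last term is at most $\mathcal E(R,a)$, by \eqref{eq:Delta} and $\|\cdot\|_1\le\sqrt n\,\|\cdot\|_2$.
\end{proof}

Let $W$ and $W'$ be independent, with the laws of $I(0,s)\wedge\log n$ and $I(0,t)\wedge\log n$ under $\Prob$. Then
\begin{equation}\label{eq:ub2}
d(s+t+2g)\le\Prob(W+W'<\log n+a)+3\drw(g)+\mathcal E(\log n,a).
\end{equation}
Indeed, convexity gives $\E\|\eta^x_{g+u}-\pi\|_{\rm TV}\le\sum_zP_g(x,z)\,\E\|\eta^z_u-\pi\|_{\rm TV}$. Replacing $P_g(x,\cdot)$ by $\pi$ costs at most $\drw(g)$. We then apply \eqref{eq:ub}. Under $\Prob$, the law of $(I_1,I_2)$ is within total variation distance $\drw(g)$ of the product of its marginals.

\section{Cutoff}\label{sec:cutoff}

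\subsection{Linear growth and concentration of the information}
We first estimate the effect of doubling the time. Set
\[
b(s)=\mu\log\big(2+H(s)/\mu\big),\qquad \Sigma(s)=I(0,s)+I(s,2s).
\]

\begin{lemma}\label{lem:double}
For every $s\ge0$ we have $\mu(s)\le2(\mu+H(s))$, and
\begin{gather}
\max_x|H_x(s)-H(s)|\le Cb(s),\label{eq:osc}\\
\big\|I(0,2s)-\Sigma(s)\wedge\log n\big\|_{L^2(\Prob)}\le Cb(s).\label{eq:defect}
\end{gather}
\end{lemma}

\begin{proof}
Let $g=j\tau$ with $j\in\N$, and put $\bar H_x=\sum_zP_g(x,z)H_z(s)$. By \eqref{eq:sub}, $\mu(g)\le j\mu$. Monotonicity of $H_x$ and concavity of the Shannon entropy give $H_x(s+g)\ge\max\{H_x(s),\bar H_x\}$. On the other hand, \eqref{eq:sub} gives $H_x(s+g)\le\min\{H_x(s),\bar H_x\}+\max_zH_z(g)$. Hence
\begin{equation}\label{eq:osc0}
|H_x(s)-H(s)|\le\max_zH_z(g)+\drw(g)\max_zH_z(s).
\end{equation}
With $j=1$ this yields $\mu(s)\le\frac43(\mu+H(s))$.

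From now on let $u=2+H(s)/\mu$ and $j=\lceil4\log_2u\rceil$. Then $\mu(s)\le2\mu u$, $2^{-j}\le u^{-4}$ and $j\mu\le Cb(s)$. So \eqref{eq:osc0} implies \eqref{eq:osc}.

Let $\Delta=I(0,2s)-\Sigma(s)\wedge\log n$. By \eqref{eq:sub} and \eqref{eq:top}, $\E\Delta_+^2\le2$. Also $\Delta_-\le\Sigma(s)$. If $s\le g$, then $\|\Sigma(s)\|_{L^2}\le Cj\mu$ by Lemma \ref{lem:basic}(b), and we are done.

If $s>g$, we apply \eqref{eq:add} with $I_1=I(0,s)$, $I_2=I(s+g,2s)$ and $R=14j\mu(s)\wedge\log n$. Since $\log k+\log(R+1)\le Cj\mu$, there is $a\le Cj\mu$ with $\mathcal E(R,a)\le2^{-j}$. By Lemma \ref{lem:basic}(b), we have $I_1+I_2\le14j\mu(s)$ except with probability $2\cdot2^{-j}$. Thus, outside an event of probability at most $4u^{-4}$,
\[
I(0,2s)\ge(I_1+I_2)\wedge\log n-a,\qquad\text{and so}\qquad\Delta_-\le a+I(s,s+g).
\]
The last expression has $L^2$ norm at most $Cj\mu$. The exceptional event contributes at most $\|\Sigma(s)\|_{L^4}(4u^{-4})^{1/4}\le C\mu$ to $\|\Delta_-\|_{L^2}$.
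\end{proof}

\begin{proposition}\label{pr:linear}
Let $h=2^{-J}\log n\ge\mu$, where $J\ge1$ is an integer. Define $s_0$ by $H(s_0)=h$, and let $T=2^Js_0$. Then
\begin{gather}
\var\big(I(0,s)\big)\le Ch\log n\qquad\text{for all }s\le T,\label{eq:var}\\
H(T)\ge(1-\gamma)\log n,\qquad\text{where}\quad\gamma=C\,\frac\mu h\log\frac{2h}\mu+C\Big(\frac h{\log n}\Big)^{1/3}.\label{eq:lin}
\end{gather}
\end{proposition}

\begin{proof}
Let $\sigma(s)$ be the standard deviation of $I(0,s)$ under $\Prob$. By the Markov property and \eqref{eq:osc}, the covariance of $I(0,s)$ and $I(s,2s)$ is at most $C\sigma(s)b(s)$. Hence the standard deviation of $\Sigma(s)$ is at most $\sqrt2\,\sigma(s)+Cb(s)$. Truncation at $\log n$ does not increase the variance, so \eqref{eq:defect} gives
\[
\sigma(2s)\le\sqrt2\,\sigma(s)+Cb(s).
\]
For $s\le2s_0$ we have $\sigma(s)\le C\mu(s)\le Ch$ and $H(2^js)\le2^{j+1}h$. Consequently
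\begin{equation}\label{eq:bj}
b(2^js)\le C\mu\big(j+\log(2h/\mu)\big)\le C(j+1)h .
\end{equation}
Iterating, we get $\sigma(2^js)\le C2^{j/2}h$ for all $j\ge0$ and $s\le2s_0$. This proves \eqref{eq:var}.

Any random variable $Y\ge0$ satisfies
\[
\E[Y\wedge\log n]\ge\E Y\wedge\log n-\min\big\{\var(Y)^{1/2},\ \E Y^2/\log n\big\}.
\]
Let $s_j=2^js_0$ and take $Y=\Sigma(s_j)$, with $j<J$. Its mean is $2H(s_j)\le\log n$, its standard deviation is at most $C2^{j/2}h$, and its second moment is at most $C4^jh^2$. By \eqref{eq:defect},
\[
\frac{H(s_{j+1})}{2^{j+1}h}\ge\frac{H(s_j)}{2^jh}-\frac{Cb(s_j)}{2^jh}-C\min\Big\{2^{-j/2},\frac{2^jh}{\log n}\Big\}.
\]
Summing over $j<J$ and using the first bound in \eqref{eq:bj} proves \eqref{eq:lin}.
\end{proof}

By concavity, $H(s)\ge(1-\gamma)(s/T)\log n$ for $s\le T$, and $H(s)\le(s/T)\log n$ for $s\ge s_0$. In particular, when $\gamma\le1/2$,
\begin{equation}\label{eq:T}
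T\le\tent\le T/(1-\gamma).
\end{equation}

\subsection{Proof of Theorem \ref{th:cutoff}}
Fix a large absolute constant $K$, and take $h=2^{-J}\log n\in[K\mu,2K\mu)$. If $c_\eps$ is small enough, Proposition \ref{pr:linear} applies with $\gamma\le1/10$. Then $\tent/2\in[T/2,5T/9]$. By concavity, the slope of $H$ on $[0,3T/4]$ is at least
\[
\frac{H(T)-H(3T/4)}{T/4}\ge\frac{\log n}{2T}.
\]
Let $a=B\sqrt{\mu\log n}$, with $B$ large depending on $\eps$, and let $w=4aT/\log n$. We decrease $c_\eps$ so that $w\le T/6$. Then $H(\tent/2+w)\ge\frac12\log n+2a$ and $H(\tent/2-w)\le\frac12\log n-2a$. By \eqref{eq:var} and Chebyshev's inequality, each of the events
\[
\big\{I(0,\tent/2+w)<\tfrac12\log n+a\big\},\qquad\big\{I(0,\tent/2-w)>\tfrac12\log n-a\big\}
\]
has probability at most $C/B^2$.

The second estimate, together with \eqref{eq:sub} and \eqref{eq:top}, gives
\[
d(\tent-2w)\ge(1-2C/B^2)(1-e^{-2a}).
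\]
The first estimate, together with \eqref{eq:ub2} for $g=j\tau$, gives
\[
d(\tent+2w+2j\tau)\le2C/B^2+3\cdot2^{-j}+\mathcal E(\log n,2a).
\]
Since $a\ge cB(\log k+\sqrt{\log n})$, the last term tends to $0$ as $B\to\infty$, uniformly over the hypergraph. We can thus choose $B$ and $j$, depending only on $\eps$, so that
\[
\tent-2w\le\tmix(\eps)\le\tent+2w+2j\tau .
\]
Finally, $H(\tau)<h$, so $\tau\le s_0\le2KT\mu/\log n$. As $T\le\tent$, the theorem follows.\qed

\subsection{Proof of Proposition \ref{pr:value}}
Since $\varrho\ge1/n$, Theorem \ref{th:cutoff} gives cutoff at $\tent$. Choose $h=2^{-J}\log n$ with $\mu\ll h\ll\log(1/\varrho)$. Then $\gamma\to0$, and by \eqref{eq:T} it suffices to show that $s_0\sim h/v$. Computing the entropy gained at each ring, we find
\[
H'(t)=v-\E\sum_A\alpha_A\sum_{x\in A}\eta(x)\log\frac{\eta(A)}{\eta(x)},\qquad\eta=\eta_t^{U_0}.
\]
The subtracted term is non-negative. We show that it is $o(v)$, uniformly in $t\le s_0$.

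Let $G=\{x:\eta(x)<\sqrt\varrho\}$ and $p=\eta(G)$. By Markov's inequality, $\E p\le2h/\log(1/\varrho)\to0$. For $x\notin G$,
\[
\sum_{A\ni x}\alpha_A\log\frac{\eta(A)}{\eta(x)}\le\sum_{A\ni x}\alpha_A\frac{\eta(A\setminus\{x\})}{\eta(x)}\le r\sqrt\varrho .
\]
By two applications of Jensen's inequality, the sites of $G$ contribute at most
\[
\sum_A\alpha_A\,\eta(A\cap G)\log\frac{|A|\,\eta(A)}{\eta(A\cap G)}\le vp+rp\log\frac1p .
\]
The claim follows, since $r\le v/\log2$ and $\varrho\to0$.\qed

\subsection{Proof of Theorem \ref{th:transitive}}
We claim that every transitive weighted graph satisfies
\begin{equation}\label{eq:claim}
\tmix(\eps)\le C_\eps\,\tau\,\mu^{-1}\log n .
\end{equation}
This suffices. If $\mu/\log n$ is small enough in terms of $\eps$, Theorem \ref{th:cutoff} gives $\tent\le2\tmix$ and bounds the window by $C_\eps\tmix\sqrt{\mu/\log n}$. By \eqref{eq:claim}, $\mu/\log n\le C\tau/\tmix$. In the opposite case, \eqref{eq:claim} gives $\tmix(\eps)\le C_\eps\tau\le C_\eps\sqrt{\tau\,\tmix}$.

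To prove \eqref{eq:claim}, let $B$ be large depending on $\eps$. If $\mu\le B$, use \eqref{eq:standard} and \eqref{eq:L2}. Otherwise let $q=1+B/\mu$, and set
\[
z(t)=\big(\E\|\eta_t^x\|_q^q\big)^{1/q}=\big(\E\,e^{-(q-1)I(0,t)}\big)^{1/q}.
\]
We have $H(\tau)=\mu-\log2\ge\mu/2$. By Lemma \ref{lem:boost}, there are absolute constants $r$ and $a$ such that $z(r\tau)^q\le2^{-9}+e^{a-B/4}$. Hence $z(r\tau)\le1/16$.

Write $\eta^x_{t+(r+3)\tau}=\xi MN$, where the three factors cover times $t$, $3\tau$ and $r\tau$. If $\Pi$ is the matrix with all rows equal to $\pi$, then
\[
\xi MN=\pi+\xi(P_{3\tau}-\Pi)N+\xi(M-P_{3\tau})N .
\]
The matrix $P_{3\tau}-\Pi$ is symmetric with absolute row sums at most $1/4$, so its norm on $\ell^q$ is at most $1/4$. The matrix $N$ is a contraction of $\ell^q$. By Lemma \ref{lem:dec},
\[
z\big(t+(r+3)\tau\big)\le\|\pi\|_q+\tfrac14z(t)+2z(r\tau)z(t)\le\|\pi\|_q+\tfrac12z(t).
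\]
Thus $z(s)\le3\|\pi\|_q$ at $s=(r+3)\tau\lceil(q-1)\log_2n\rceil$. Since $\mu\le2\log n$, we have $s\le CB\tau\mu^{-1}\log n$, and Markov's inequality gives
\[
\Prob\big(I(0,s)<\tfrac34\log n\big)\le9n^{-(q-1)/4}\le9e^{-B/8}.
\]
Now apply \eqref{eq:ub2} with $t=s$, $a=\frac12\log n$ and $g=\lceil B\rceil\tau$. As $\log n\ge B/2$, all three terms are small when $B$ is large. This proves \eqref{eq:claim}.\qed

\section{Mixing profiles}\label{sec:profiles}

In this section we prove Theorem \ref{th:profiles}. Write $t=\tmix$, $g=\sqrt{\tau t}$ and $a=\log k+10\log\log n$. Then $g\ll t$, $a\ll\log n$, and
\[
\eps_n=\drw(g)+\mathcal E(\log n,a)\to0 .
\]
For $s>0$ and $i\ge1$, let $I_i=I\big(i(s+g)-s,\,i(s+g)\big)$. The law of $(I_1,\dots,I_j)$ is within total variation distance $j\eps_n$ of that of $j$ independent copies of $I(0,s)$. By iterating \eqref{eq:add}, we have, except with probability $j\eps_n$,
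\begin{equation}\label{eq:many}
I\big(0,j(s+g)\big)\ge(I_1+\dots+I_j)\wedge\log n-ja .
\end{equation}

\subsection{Convergence to a subordinator}
We first show that
\begin{equation}\label{eq:small}
s\ll t\quad\Longrightarrow\quad H(s)\ll\log n .
\end{equation}
If not, then by \eqref{eq:top} there is $\delta>0$ such that $\Prob(I(0,s)>\delta\log n)>\delta$ along a subsequence. For a large fixed $j$, \eqref{eq:many} shows that $I(0,j(s+g))\ge\frac34\log n$ with probability at least $0.99$. By \eqref{eq:ub2}, $d(2j(s+g)+2g)<1/4$ for large $n$. This is impossible, because $2j(s+g)+2g\ll t$.

Now let $m=m_n\to\infty$ so slowly that
\[
m\Big(\eps_n+\frac{a+H(g)}{\log n}+\frac gt\Big)\to0 .
\]
Take $s=t/m-g$ and $W_i=1\wedge(I_i/\log n)$. For $j=O(m)$ we have
\begin{equation}\label{eq:array}
\frac{I(0,jt/m)}{\log n}-1\wedge\sum_{i\le j}W_i\longrightarrow0\quad\text{in probability}.
\end{equation}
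The lower bound is \eqref{eq:many}. The upper bound follows from \eqref{eq:sub} and \eqref{eq:top}, since the total information of the gaps has mean $jH(g)\ll\log n$. Up to an error $o(1)$ in total variation, these $W_i$ are independent.

By \eqref{eq:small}, $\E W_1\to0$. Moreover $m\,\E W_1$ is bounded. Otherwise, along a subsequence, we could choose $j\ll m$ with $j\,\E W_1\to\infty$. A sum of independent $[0,1]$-valued variables has variance at most its mean, so the sum in \eqref{eq:array} would diverge in probability. This contradicts \eqref{eq:small}.

Along a further subsequence, the measures $m\,w\,\Prob(W_1\in{\rm d}w)$ therefore converge weakly to a finite measure $\nu$ on $[0,1]$. For $\lambda,\beta>0$,
\[
\E\exp\Big(-\lambda\sum_{i\le\beta m}W_i\Big)\longrightarrow\exp\Big(-\beta\int\frac{1-e^{-\lambda w}}w\,\nu({\rm d}w)\Big),
\]
where the integrand is $\lambda$ at $w=0$. The limit is $\E e^{-\lambda S_\beta}$ for a subordinator $S$ with drift $\nu(\{0\})$. By \eqref{eq:sub}, \eqref{eq:small} and Lemma \ref{lem:basic}(a), replacing the time $\lfloor\beta m\rfloor t/m$ by $\beta t$ changes the information by $o(\log n)$ in probability. This proves the first assertion of (b).

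From \eqref{eq:top} we obtain
\begin{equation}\label{eq:prof-lb}
\liminf d(\beta t)\ge\Prob(S_\beta<1).
\end{equation}
Let $\beta',\beta''>0$ with $\beta'+\beta''<\beta$, and let $S'$ be an independent copy of $S$. By \eqref{eq:ub2},
\[
\limsup d(\beta t)\le\Prob\big(1\wedge S_{\beta'}+1\wedge S'_{\beta''}\le1\big).
\]
If $S$ is not compound Poisson, then $S'_{\beta''}>0$ almost surely, and the right-hand side is at most $\Prob(S_{\beta'}<1)$. Letting $\beta'\uparrow\beta$ completes the proof of (b).

\subsection{The cutoff criterion}
We use two standard facts. The essential infimum of $S_\beta$ is $\beta$ times the drift, and $S_\beta$ is unbounded unless $S$ has no jumps. It is enough to argue along a subsequence as in (b). There, by \eqref{eq:top},
\[
H(\beta t)/\log n\to\varphi(\beta)=\E[1\wedge S_\beta].
\]
Since $d(t)=1/4$, \eqref{eq:prof-lb} shows that $S$ is not zero. So $\varphi$ is continuous and concave, with $\varphi(0)=0$ and $\varphi(\infty)=1$. Let $\beta_0$ be the unique solution of $\varphi(\beta_0)=1/2$. Then $\tent/t\to2\beta_0$ and $H(\tent)/\log n\to\varphi(2\beta_0)$.

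Suppose that cutoff occurs. By \eqref{eq:prof-lb}, $S_\beta\ge1$ almost surely for all $\beta>1$, so the drift is at least $1$. Then (b) gives $S_\beta<1$ almost surely for all $\beta<1$. Hence $S_\beta=\beta$, and therefore $\tent\sim t$ and $H(\tent)\sim\log n$.

Conversely, suppose that $\varphi(2\beta_0)=1$. Then the drift is at least $1/(2\beta_0)$, so $S_{\beta_0}\ge1/2$. Since $\varphi(\beta_0)=1/2$, we must have $S_\beta=\beta/(2\beta_0)$, and (b) gives cutoff.

Finally, in the transitive case \eqref{eq:small} gives $\mu=\log k+H(\tau)\ll\log n$, and Theorem \ref{th:cutoff} applies.\qed

\section{Comparable timescales}\label{sec:max}

When $\tmix\asymp\trw$, there is no room for a gap of length $\trw$. Instead, we replace the dynamics by its mean one short interval at a time. Lemma \ref{lem:dec} turns this into a renewal inequality for $\ell^q$ norms, with $q-1$ of order $1/\log n$.

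Assume the hypotheses of Theorem \ref{th:max}, and let $T=T_n$ satisfy $\limsup\drw(T)<1$. The analogue of \eqref{eq:top} for the walk, combined with \eqref{eq:AEP}, shows that $\Hrw(T)\sim\log n$. The function $\Hrw$ is concave, by the proof of Lemma \ref{lem:basic}(c) without the conditioning on $\omega$. Using \eqref{eq:AEP} again, we get
\begin{equation}\label{eq:annealed}
\Prob\big(-\log P_{\beta T}(U_0,U_{\beta T})<(\beta-\delta)\log n\big)\to0,\qquad\beta\in[0,1],\ \delta>0 .
\end{equation}
Pass to a subsequence along which $\varphi(\beta)=\lim H(\beta T)/\log n$ exists for all $\beta>0$. By concavity, $\varphi(\beta)/\beta$ increases to a limit $\kappa\in[0,\infty]$ as $\beta\downarrow0$.

\begin{proposition}\label{pr:kappa}
If $\kappa<1$, then $d(T)\to1$. If $\kappa\ge1$, then $H(T)\sim\log n$, and $d((1+\delta)T)\le\drw(T)+o(1)$ for every $\delta>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:max}]
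It suffices to argue along subsequences as above. For $T=\max\{\tent,\trw(\eps')\}$ we have $\varphi(1/2)\ge1/2$. So $\kappa\ge1$, and the upper bound follows.

For $T=\tmix(\eps)$ we have $\drw(T)\le d(T)\le\eps$. So $T\ge\trw(\eps)$ and $\kappa\ge1$. Then $H(T)\sim\log n$, and concavity gives $\tent\le(1+o(1))T$.
\end{proof}

The next three subsections prove Proposition \ref{pr:kappa}.

\subsection{Short times}
Suppose that $\kappa<\infty$. By \eqref{eq:sub}, $I(0,\beta T)/\log n$ is at most a sum of $r$ independent copies of $I(0,\beta T/r)/\log n$. This sum has mean at most $\kappa\beta+o(1)$. By Lemma \ref{lem:basic}(b), its variance is at most $C\kappa^2\beta^2/r+o(1)$. Since $r$ is arbitrary,
\begin{equation}\label{eq:kappa}
\E\big(I(0,\beta T)/\log n-\kappa\beta\big)_+\to0 .
\end{equation}
For $\kappa<1$, this and \eqref{eq:top} give $d(T)\to1$.

From now on $\kappa\ge1$. We claim that for every $\delta>0$,
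\begin{equation}\label{eq:meso}
\lim_{\beta\downarrow0}\limsup_{n\to\infty}\Prob\big(I(0,\beta T)<(1-\delta)\beta\log n\big)=0 .
\end{equation}
If $\kappa<\infty$, then by \eqref{eq:kappa} the mean of $\big(\kappa-I(0,\beta T)/(\beta\log n)\big)_+$ tends to $\kappa-\varphi(\beta)/\beta$, and Markov's inequality applies. If $\kappa=\infty$, fix $r$. For small $\beta$ we have $\varphi(\beta/r)\ge4\beta$. Lemma \ref{lem:boost}, with $t=\beta T/r$ and $a=\sqrt{\log n}$, bounds the limit superior by $(1-c)^r$. Letting $r\to\infty$ proves \eqref{eq:meso}.

\subsection{A renewal inequality}
We upgrade \eqref{eq:meso} to
\begin{equation}\label{eq:macro}
\Prob\big(I(0,\beta T)<(\beta\wedge1-\delta)\log n\big)\to0,\qquad\beta,\delta>0 .
\end{equation}
In particular, this gives $H(T)\sim\log n$.

Fix $\delta\in(0,1/4)$, and an integer $L\ge1/\delta$ with $6e\sum_{i\ge L}e^{-\delta i}\le1/2$. Let $m$ be a large integer and let $u=T/m$. Define $q$ by $1-1/q=m/\log n$, so that $q\to1$ and $k^{q-1}\to1$. Put
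\[
z_i=\big(\E\|\eta^x_{iu}\|_q^q\big)^{1/q}=\big(\E\,e^{-qm\,I(0,iu)/\log n}\big)^{1/q}.
\]
By \eqref{eq:meso} and \eqref{eq:annealed}, if $m$ is large enough and then $n$ is large enough,
\[
z_i\le2e^{-(1-\delta)i}\quad(i\le L^2),\qquad\|P_{iu}(x,\cdot)\|_q\le2e^{-i}\quad(i\le m).
\]

Fix $j$ with $L<j\le m$. For $L\le i\le j$, let $N_i=P_{(i-L)u}M_{(j-L)u,ju}$. The matrix $N_i$ is a conditional expectation of $M_{(j-i)u,ju}$, and its last factor is a contraction of $\ell^q$. Hence, for every $y\in V$,
\[
\big(\E\|N_i(y,\cdot)\|_q^q\big)^{1/q}\le\min\{z_i,\,2e^{-(i-L)}\}\le2e^{-(1-\delta)i}.
\]
Here we used the first term for $i\le L^2$ and the second for $i>L^2$. Since $N_{i+1}=P_uN_i$, we have the telescoping identity
\[
\eta^x_{ju}=N_j(x,\cdot)+\sum_{i=L}^{j-1}\eta^x_{(j-i-1)u}\big(M_{(j-i-1)u,(j-i)u}-P_u\big)N_i .
\]
In each summand the three factors are independent. For large $n$ we have $(2k^{q-1})^{1/q}\le3$, so Lemma \ref{lem:dec} yields
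\[
z_j\le2e^{-(1-\delta)j}+6\sum_{i=L}^{j-1}z_{j-i-1}\,e^{-(1-\delta)i}.
\]

Let $y_j=e^{(1-2\delta)j}z_j$. By the choice of $L$, we get $y_j\le2+\frac12\max_{l<j}y_l$ for $L<j\le m$. For $j\le L$ we have $y_j\le e^L$, because $z_j\le1$. Thus $y_j\le e^L$ for all $j\le m$. By Markov's inequality,
\[
\Prob\big(I(0,ju)<(1-3\delta)(j/m)\log n\big)\le e^{q(L-\delta j)} .
\]
Take $j=\lfloor(\beta\wedge1)m\rfloor$, and pass from time $ju$ to time $\beta T$ by Lemma \ref{lem:basic}(a). Letting $n\to\infty$, then $m\to\infty$, and then $\delta\to0$ proves \eqref{eq:macro}.

\subsection{From entropy to total variation}
Fix $\delta>0$ and an integer $m\ge1/\delta$. Let $u=T/m$ and $t_i=\delta T+iu$. Put $N_i=P_{(m-i)u}M_{t_m,t_m+\delta T}$ for $0\le i\le m$. Then
\[
\eta^x_{(1+2\delta)T}=\eta^x_{t_0}N_0+\sum_{i=1}^m\eta^x_{t_{i-1}}\big(M_{t_{i-1},t_i}-P_u\big)N_i .
\]
The first term contains the factor $P_T$, so it is within total variation distance $\drw(T)$ of $\pi$. We show that each summand has expected $\ell^1$ norm $o(1)$.

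The factors $\xi=\eta^x_{t_{i-1}}$ and $N=N_i$ cover times $\beta_1T$ and $\beta_2T$, where $\beta_1,\beta_2\ge\delta$ and $\beta_1+\beta_2\ge1+\delta$. Hence the thresholds $\theta_l=n^{\delta/4-\beta_l\wedge1}$ satisfy $\theta_1\theta_2\le n^{-1-\delta/2}$. By \eqref{eq:macro}, and by Jensen's inequality in the case of $N$,
\[
\E\|(\xi-\theta_1)_+\|_1\to0,\qquad\max_y\E\|(N(y,\cdot)-\theta_2)_+\|_1\to0 .
\]
By Lemma \ref{lem:dec} with $q=1$, replacing $\xi$ and $N$ by $\xi\wedge\theta_1$ and $N\wedge\theta_2$ costs $o(1)$ in expected $\ell^1$ norm. By the same lemma with $q=2$, the truncated summand has expected $\ell^1$ norm at most $(2nk\theta_1\theta_2)^{1/2}$, which tends to $0$. Thus $d((1+2\delta)T)\le\drw(T)+o(1)$. This completes the proof of Proposition \ref{pr:kappa}.\qed

\subsection{Proof of Corollary \ref{cor:abelian}}
We verify \eqref{eq:AEP}, following the approach of \cite{P-S}; see also \cite{HHPS}. Let $D$ be the degree. Rescale time so that the walk jumps at rate one, and start it at the identity. Write $p$ for the law of $U_t$.

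Inserting a uniformly chosen generator at any point of the trajectory multiplies $U_t$ by a uniformly chosen generator, by conjugation invariance. The Poincar\'e inequality for Poisson processes therefore gives, for every function $f$,
\begin{equation}\label{eq:poinc}
\var\big(f(U_t)\big)\le\frac tD\sum_{\{x,y\}}\big(p(x)+p(y)\big)\big(f(x)-f(y)\big)^2 ,
\end{equation}
where the sum runs over the edges.

For $t\le1$, the expectation in \eqref{eq:AEP} is at most $2\Hrw(1)\le2\log D+C$. Let $t\ge1$, and let $K$ be the number of jumps by time $t$. For neighbors $x$ and $y$, appending one jump gives
\[
p(y)\ge\frac tD\,p(x)\,\E\big[(K+1)^{-1}\mid U_t=x\big].
\]
Also $\E[K\mid U_t=x]\le\log(\E e^K/p(x))\le2t-\log p(x)$. By Jensen's inequality, if $p(x)\ge n^{-2}$, then $\log(p(x)/p(y))\le\Lambda=\log\big(D(3+2\log n)\big)$.

Take $f=-\log\max\{p,n^{-2}\}$. On an edge with $w=|\log(p(x)/p(y))|>0$ we have
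\[
|f(x)-f(y)|\le\Lambda\wedge w,\qquad\frac{p(x)+p(y)}{|p(x)-p(y)|}=\coth\frac w2\le1+\frac2w .
\]
So the summand in \eqref{eq:poinc} is at most $(\Lambda+2)\,|p(x)-p(y)|\,w$. By concavity of $\Hrw$,
\[
\var\big(f(U_t)\big)\le(\Lambda+2)\,t\,\Hrw'(t)\le(\Lambda+2)\log n\ll(\log n)^2 .
\]
Finally, $\E|f(U_t)+\log p(U_t)|\le1/n$. This proves \eqref{eq:AEP}.\qed

\section{Sharpness of the conditions in Theorem \ref{th:transitive}}\label{sec:sharp}

Both examples add a rare shortcut to a model with cutoff, in the spirit of \cite[Example 18.7]{LP} and \cite[Section 8]{CQS24}.

\subsection{The relaxation time cannot replace $\trw$}
Let $V=\{0,1\}^D$. Give rate $1$ to each edge of the hypercube, and add rate $2/(n\log D)$ to every pair of sites. This weighted graph is transitive, and $\trel\le1$. The walk refreshes each coordinate at rate $1$, and jumps to a uniform site at rate $1/\log D$. The hypercube walk has cutoff at $\frac12\log D$, so
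\begin{equation}\label{eq:half}
\drw(\beta\log D)\to e^{-\beta}\,\mathbf 1_{\beta<1/2},\qquad\beta\ne1/2 .
\end{equation}
By tensorization of entropy, the relative entropy of any $\eta$ with respect to $\pi$ is at most the sum, over the hypercube edges, of the entropy gained by averaging that edge. Hence $H(s)\ge(1-e^{-s})\log n$. For $s=\sqrt{\log D}$, this and \eqref{eq:top} show that $I(0,s)/\log n\to1$ in probability. Then \eqref{eq:ub} gives $d(2s+g)\le\drw(g)+o(1)$ for every $g$. So $d$ also satisfies \eqref{eq:half}. There is no cutoff, although $\tmix\gg\trel$.

\subsection{Transitivity cannot be dropped}
Give rate $1/n$ to every pair of sites, and add rate $1$ to every pair inside a set $G$ of size $\lfloor n/\log n\rfloor$. The walk jumps to a uniform site at rate $1/2$. So $\trw=O(1)$, and $\tmix=O(\log n)$ by \eqref{eq:L2}.

Started outside $G$, the chunk avoids $G$ up to time $\log n$ with probability $e^{-1/2}+o(1)$. Outside $G$ it is hit at rate at most $1$, and each hit adds at most $\log2$ to the information. By \eqref{eq:top}, $d(\log n)\ge e^{-1/2}-o(1)$. Hence $\tmix\asymp\log n\gg\trw$.

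Under $\Prob$, the chunk lies in $G$ at some integer time $j\le\tmix/2-1$ with probability bounded away from $0$. Let $u=n^{-1/2}$. From a site of $G$, the fast edges alone bring the mass within $o(1)$ of the uniform distribution on $G$ by time $u$, by \eqref{eq:L2}. The slow edges affect an expected mass $O(u)$. So, at the first such $j$, we have $I(j,j+u)\ge\log|G|-1$ with probability $1-o(1)$.

Apply Lemma \ref{lem:basic}(a) with $a=\sqrt{\log n}$, and take a union bound over $j$. It follows that $I(0,\tmix/2)\ge(1-o(1))\log n$ with probability bounded away from $0$. If cutoff occurred, then $I(0,\tmix/2)/\log n$ would tend to $1/2$ in probability, by Section \ref{sec:profiles}. Thus there is no cutoff.

\end{document}
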